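\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title[The Duffin--Schaeffer conjecture for polynomial shifts]{The inhomogeneous Duffin--Schaeffer conjecture holds for almost every nonlinear polynomial shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\ge2$. We prove that almost every real polynomial $\theta$ of degree $D$ has the following property. For every $\psi:\N\to[0,\infty)$, the set of $x\in[0,1]$ for which
\[
|qx-a-\theta(x)|<\psi(q),\qquad \gcd(a,q)=1,
\]
has infinitely many solutions is null or conull according as $\sum\varphi(q)\psi(q)/q$ converges or diverges. Without the coprimality condition the same holds with $\sum\psi(q)$, so for these shifts Khintchine's theorem needs no monotonicity. Among constant shifts, the first statement is known to fail on a residual set, and the second always fails. We also show that both statements fail for every polynomial of degree one.
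\end{abstract}
\maketitle

\section{Introduction}

Let $\lambda$ be Lebesgue measure and let $\psi:\N\to[0,\infty)$. Khintchine \cite{Khin} proved that, for non-increasing $\psi$, the inequality $|qx-a|<\psi(q)$ has infinitely many solutions for almost no or almost all $x$, according as
\begin{equation}\label{eq:K}
\sum_{q=1}^\infty\psi(q)
\end{equation}
converges or diverges. Duffin and Schaeffer \cite{DS} found that this is false for general $\psi$. They proposed to require $\gcd(a,q)=1$ and to use the series
\begin{equation}\label{eq:DS}
\sum_{q=1}^\infty\frac{\varphi(q)}q\psi(q).
\end{equation}
Their conjecture is now a theorem of Koukoulopoulos and Maynard \cite{KM}.

In the inhomogeneous problem one approximates a shift $\theta$. As is usual in the inhomogeneous theory on manifolds \cite{Bad,BBV}, we allow $\theta$ to be a function of $x$. Put
\[
W_\theta(\psi):=\bigl\{x\in[0,1]:|qx-a-\theta(x)|<\psi(q)\text{ for infinitely many }(a,q)\in\Z\times\N\bigr\},
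\]
and define $W^*_\theta(\psi)$ in the same way with the extra condition $\gcd(a,q)=1$.

\medskip
\noindent\textbf{Inhomogeneous Duffin--Schaeffer conjecture for the shift $\theta$.}
\emph{For every $\psi$, the measure of $W_\theta^*(\psi)$ is $0$ if \eqref{eq:DS} converges and $1$ if \eqref{eq:DS} diverges.}
\medskip

The conjecture was posed for constant $\theta$ (see \cite{Ram}), and in that form it was recently disproved. He and Liao \cite{HL} showed that it fails for all nonzero rational shifts and for a residual set of real shifts. Independently, Hauke-Treuer, Maynard and Pollington \cite{HMP} gave counterexamples for nonzero rational shifts and certain Liouville shifts. Earlier, Ram\'irez \cite{Ram} had shown that there is no constant $\theta$ for which the divergence of \eqref{eq:K} always gives $\lambda(W_\theta(\psi))=1$.

The known positive results for arbitrary $\psi$ either weaken the statement or raise the dimension. The weak conjecture says that the divergence of \eqref{eq:DS} implies $\lambda(W_\theta(\psi))=1$, and it has no matching convergence half. It was proved for rational $\theta$ by Beresnevich, Hauke and Velani \cite{BHV} and for all constant $\theta$ in \cite{OAI}. Hauke and Ram\'irez \cite{HR} proved the coprime statement in dimensions at least three. Allen, Hauke-Treuer and Ram\'irez \cite{AHR} removed monotonicity from the inhomogeneous Khintchine theorem in dimension two. On the line, as far as we know, the conjecture has not been established for any nonzero shift.

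Our main result is that it holds for typical shifts as soon as they are allowed to be curved. We identify the real polynomials of degree at most $D$ with $\R^{D+1}$.

\begin{theorem}\label{t:main}
Let $D\ge2$. Lebesgue almost every polynomial $\theta$ of degree $D$ has the following property. For every $\psi:\N\to[0,\infty)$,
\[
\lambda(W^*_\theta(\psi))=\begin{cases}0,&\text{if \eqref{eq:DS} converges},\\1,&\text{if \eqref{eq:DS} diverges},\end{cases}
\qquad
\lambda(W_\theta(\psi))=\begin{cases}0,&\text{if \eqref{eq:K} converges},\\1,&\text{if \eqref{eq:K} diverges}.\end{cases}
\]
\end{theorem}

\begin{remark}
The point of the theorem is that the exceptional set of shifts does not depend on $\psi$. For one fixed $\psi$, the statement about $W_\theta(\psi)$ holds for almost every constant $\theta$, by the doubly metric theorem of Cassels \cite[Chapter VII]{Cas}. By Ram\'irez's result, no constant works for all $\psi$.
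\end{remark}

\begin{remark}
The counterexamples for constant shifts make the approximation intervals of many denominators pile up at the same places. For a curved shift, the overlaps between two denominators are counted by lattice points near the graph of $\theta$. We do not estimate each of these counts. We use decoupling for the cone, and a spectral estimate, to show that no set of denominators contains too many pairs with a large count. The method gives no explicit example. We expect the conclusion to hold for every polynomial of degree at least two, but we cannot prove it for $\theta(x)=x^2$.
\end{remark}

The condition $D\ge2$ is sharp. In degree one, even the weak conjecture fails for every shift.

\begin{theorem}\label{t:linear}
Let $\theta(x)=\beta x+\gamma$ with $\beta\ne0$. Then there is a function $\psi:\N\to[0,\frac12)$ for which \eqref{eq:DS} diverges and $\lambda(W_\theta(\psi))=0$.
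\end{theorem}

\section{Proof of Theorem \ref{t:main}}

We treat the two statements together. For $W_\theta^*$ put $f(q)=\varphi(q)/q$, and call a numerator $a$ \emph{admissible} if $\gcd(a,q)=1$. For $W_\theta$ put $f(q)=1$, and call every $a$ admissible. Write
\[
\psi^*(q)=f(q)\psi(q),\qquad
F_q(x)=\#\{a\text{ admissible}:|qx-a-\theta(x)|<\psi(q)\}.
\]
For large $q$ and bounded $x$, each numerator defines an interval of length $O(\psi(q)/q)$. Hence $\int_0^1F_q\ll\psi^*(q)$ whenever $\psi^*(q)\le1$, and the convergence statements follow from the Borel--Cantelli lemma.

We write $e(t)=\exp(2\pi\sqrt{-1}\,t)$, $\|t\|$ for the distance from $t$ to $\Z$, and $|v|$ for the maximum norm of $v=(i,j)$. Let $\kappa$ be a sufficiently small absolute constant, put
\[
\kappa_2=10^{-2}\kappa,\qquad\kappa_3=10^{-4}\kappa,\qquad\kappa_4=10^{-6}\kappa,
\]
and let $\varepsilon>0$ be sufficiently small in terms of $\kappa$.

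\subsection{Reduction to a second moment}

Fix a polynomial $\theta_*$ with $\theta_*''(0)\ne0$. Choose a small ball around $\theta_*$ in $\R^{D+1}$ and a closed interval $I_0$ centred at $0$, with $3I_0\subset(-1,1)$, so that $|\theta_0''|\asymp1$ on $3I_0$ for all $\theta_0$ in the ball. Let $\theta_0$ be random, with a smooth density that is supported in the ball and positive near $\theta_*$. Let $(\xi,\zeta)$ be independent of $\theta_0$ and uniform in a fixed unit square. Put
\[
\theta(x)=\zeta+\theta_0(x-\xi),\qquad I=\xi+I_0.
\]
Implied constants may depend on these fixed data, and $q_0$ is large in terms of them.

\begin{proposition}\label{p:second}
Almost surely there is a number $C$ with the following property. If $S$ is a finite set of integers $q\ge q_0$, and
\begin{equation}\label{eq:block}
q^{-1-\kappa}\le\psi(q)\le\frac1{f(q)}\quad(q\in S),\qquad\sum_{q\in S}\psi^*(q)\le2,
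\end{equation}
then $\int_I\bigl(\sum_{q\in S}F_q\bigr)^2\le C$.
\end{proposition}

Let us deduce the theorem. Suppose that the conclusion of the proposition holds and that $\sum\psi^*(q)=\infty$. The sum still diverges after we replace $\psi$ by $\min(\psi,1/f)$ and discard those $q$ with $\psi(q)<q^{-1-\kappa}$. So there are sets $S_n$ satisfying \eqref{eq:block}, with $\min S_n\to\infty$ and $\sum_{q\in S_n}\psi^*(q)\to s\in[1,2]$.

Admissible numerators are equidistributed, so $\int_{I'}F_q=(2\lambda(I')+o(1))\psi^*(q)$ for every interval $I'\subset I$. The functions $\sum_{q\in S_n}F_q$ are bounded in $L^2(I)$, and therefore they converge weakly to $2s$. Consequently the $F_q$ cannot all vanish, from some point on, on a subset of $I$ of positive measure. Thus almost every $x\in I$ has infinitely many solutions.

For fixed $\zeta$, the map $(\theta_0,\xi)\mapsto(\theta,\xi)$ preserves volume. Countably many choices of the data cover all $(\theta,\xi)$ with $\theta''(\xi)\ne0$. By Fubini's theorem, for almost every $\theta$, almost every $\xi$ has a neighbourhood on which the divergence statement holds for all $\psi$. Passing to a countable subcover gives Theorem~\ref{t:main}.

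\subsection{Classification of pairs}

It remains to prove Proposition~\ref{p:second}. The number of $a$ modulo $q$ such that $a$ and $a+k$ are both admissible is $O(qf(q)^2k/\varphi(k))$. Summing over $1\le k<2\psi(q)$ gives $\int_IF_q^2\ll\psi^*(q)+\psi^*(q)^2$. So the diagonal terms contribute $O(1)$.

Let $r<q$ be in $S$. We use $a$ for numerators of $q$ and $b$ for numerators of $r$. Suppose first that $r\le q^{1/4}$. There are $O(rf(r))$ relevant $b$. For each of them, the $a$ whose intervals meet that of $b$ lie in an interval of length $O(q\psi(r)/r)$, and $q\psi(r)/r\ge q^{1/4}$. The upper bound sieve then gives $\int_IF_qF_r\ll\psi^*(q)\psi^*(r)$.

From now on $r>q^{1/4}$. Let $X$ and $N$ be the powers of two with
\[
X\le q<2X,\qquad\frac1{2N}<\max\Bigl(\frac{\psi(q)}q,\frac{\psi(r)}r\Bigr)\le\frac1N,
\]
and put
\[
d=q-r,\qquad\mu=\frac{qr}N,\qquad J=\frac d\mu,\qquad\delta=\min\Bigl(\frac{\psi(q)}q,\frac{\psi(r)}r\Bigr).
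\]
Each pair $(a,b)$ contributes $O(\delta)$ to $\int_IF_qF_r$, and
\begin{equation}\label{eq:basic}
\delta\mu\asymp\psi(q)\psi(r),\qquad r\psi(q)+q\psi(r)\asymp\mu,\qquad1\le N\le r^{2+\kappa}.
\end{equation}
We write $A\lesssim B$ for $A\ll X^{O(\varepsilon)}B$. For instance, $\sum_{n\in S,\,n<2X}\psi(n)\lesssim1$. A quantity is \emph{negligible} if it is $O_k(X^{-k})$ for every $k$.

To the pair we attach the lattice
\[
\Lambda=\{(kq-k'r,\,k-k'):k,k'\in\Z\}=\{(i,j)\in\Z^2:i\equiv jq\ (\mathrm{mod}\ d)\},
\]
which has covolume $d$. Since $q\equiv r\pmod d$, the divisor bound gives the following fact.
\begin{itemize}
\item[$(*)$] If $n$ and $v=(i,j)$ are given, with $i\ne jn$ and $|v|\le X^3$, then the number of pairs $\{q,r\}\ni n$ with $v\in\Lambda$ is $\lesssim1$.
\end{itemize}
Let $\mathcal C=\{(i,j):|i|\le C_0|j|\}$, where $C_0>1+2|\theta_0'|$ on $3I_0$ for all $\theta_0$ in the ball. We call the pair
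\begin{itemize}
\item \emph{resonant} if $J\le1$, or if $\mu\ge X^\kappa$ and $\Lambda$ contains a vector with $0<|v|\le X^{\kappa_2}$;
\item \emph{sparse} if it is not resonant and $\mu\ge X^\kappa$;
\item \emph{dense} if it is not resonant and $\mu<X^\kappa$.
\end{itemize}

\subsection{Resonant pairs}

This step uses overlap and anatomy estimates in the manner of Erd\H os \cite{Erd}, Vaaler \cite{Vaa} and Pollington--Vaughan \cite{PV}.

If $J\le1$, take $v=(0,d/\gcd(q,r))$. Otherwise take a primitive vector $v=(i,j)$ of $\Lambda$ with $|v|\le X^{\kappa_2}$. In that case $d>X^\kappa$, so we may assume $j>0$. In both cases
\[
u=\frac{jr-i}d\asymp\frac{jr}d,\qquad u'=\frac{jq-i}d=u+j\asymp\frac{jq}d
\]
are coprime positive integers, and $i=u'r-uq$. Put
\[
g(x)=j\theta(x)-ix,\qquad\eta=u\psi(q)+u'\psi(r)\asymp\frac jJ,\qquad T=|v|+\eta.
\]
If $x\in I$ lies in the intervals of both $a$ and $b$, then the integer $t=ua-u'b$ satisfies $|t-g(x)|<\eta$. In particular $|t|\ll T$.

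For fixed $t$, the pairs $(a,b)$ form a progression $(a_0+u'k,b_0+uk)$ with $k\in\Z$. Let $\Pi_t$ be the density of those $k$ for which both numerators are admissible.

If $J>1$, let $\ell_t$ be the measure of $\{x\in I:|t-g(x)|<\eta\}$. Then $k$ lies in at most two intervals of length $O(\ell_td/j+\log X)$, and the upper bound sieve leaves $O(\ell_t\Pi_td/j+X^\varepsilon)$ values of $k$. If $J\le1$, put $\ell_t=1$. Then $k$ lies in an interval of length $O(d/j)$, and admissibility has period $d/j=\gcd(q,r)$, so the same bound holds without the term $X^\varepsilon$. By \eqref{eq:basic}, in both cases
\begin{equation}\label{eq:lines}
\int_IF_qF_r\ll\psi^*(q)\psi^*(r)+\frac{\psi(q)\psi(r)}\eta\sum_{|t|\ll T}\ell_t\Pi_t.
\end{equation}

Put $P=\prod_{p\mid uu',\,p>T}(1+1/p)$. We claim that, for $|t|\ll T$,
\begin{equation}\label{eq:Pi}
\Pi_t\ll f(q)f(r)P\log^2(2T),\qquad\sum_{t\in B}\Pi_t\ll f(q)f(r)P\,\lambda(B),
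\end{equation}
where $B$ is any interval in this range with $\lambda(B)\gg T^{1/2}$. This is trivial when $f=1$. In the coprime case let $m=\gcd(u',q)\gcd(u,r)$. A computation at each prime gives
\[
\Pi_t\le f(q)f(r)\,\frac m{\varphi(m)}\,\mathbf 1_{\gcd(t,m)=1}\,\frac{\gcd(t,q,r)}{\varphi(\gcd(t,q,r))}.
\]
For $t\ne0$ the last factor is at most $|t|/\varphi(|t|)$. For $t=0$ and $i\ne0$ it is $O(\log 2T)$, because $\gcd(q,r)\mid i$. For $t=i=0$ we have $1<u'\mid m$, so $\Pi_0=0$. The first bound in \eqref{eq:Pi} follows. The second follows from Shiu's theorem \cite{Shiu}, which gives
\[
\sum_{\substack{0\ne t\in B\\\gcd(t,m)=1}}\frac{|t|}{\varphi(|t|)}\ll\lambda(B)\prod_{p\mid m,\ p\le T}\Bigl(1-\frac1p\Bigr).
\]
By testing only one numerator, we also have
\begin{equation}\label{eq:onesided}
\Pi_t\le f(n)\frac{u_n}{\varphi(u_n)}\quad\text{for }n\in\{q,r\},\qquad\text{where }u_q=u',\ u_r=u.
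\end{equation}

If $J\le1$, then $T\asymp\eta$, and \eqref{eq:lines} and \eqref{eq:Pi} give
\begin{equation}\label{eq:Pbound}
\int_IF_qF_r\ll\psi^*(q)\psi^*(r)P.
\end{equation}
Now let $J>1$, so that $T\asymp|v|$. Let $\Phi(v)$ be the minimum of $g$ on $I$ if $\theta''>0$ there, and the maximum otherwise. If $v\notin\mathcal C$, then $|g'|\gg|v|$, so $\ell_t\ll\eta/|v|$ and \eqref{eq:Pbound} holds again. If $v\in\mathcal C$, then $|g''|\asymp|v|$. Hence $|g'|^2\gg|v||g-\Phi(v)|$, and
\[
\ell_t\ll\eta\,|v|^{-1/2}\bigl(|t-\Phi(v)|+\eta\bigr)^{-1/2}.
\]
Split the sum in \eqref{eq:lines} dyadically according to $|t-\Phi(v)|+\eta$. By \eqref{eq:Pi}, the terms for which this quantity is at least $|v|^{1/2}$ obey \eqref{eq:Pbound}. For the remaining terms,
\[
\frac1\eta\sum_t\ell_t\ll|v|^{-1/4}+Y,\qquad Y:=|v|^{-1/2}\bigl(\|\Phi(v)\|+\eta\bigr)^{-1/2}.
\]
So they too obey \eqref{eq:Pbound}, unless
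\begin{equation}\label{eq:tangent}
v\in\mathcal C\qquad\text{and}\qquad\|\Phi(v)\|+\eta<|v|^{-9/10}.
\end{equation}
When \eqref{eq:tangent} holds, \eqref{eq:onesided} shows that it suffices to add to \eqref{eq:Pbound} the term
\begin{equation}\label{eq:extra}
\psi^*(n)\,\psi(n')\,(|v|\eta)^{-1/2}\frac{u_n}{\varphi(u_n)},
\end{equation}
where $\{n,n'\}=\{q,r\}$ in either order.

We first sum \eqref{eq:Pbound}. The pairs with $P\le9$ contribute $O(1)$. Assign each other pair to a member $n$ with the larger value of $\psi^*$, and suppose that $T_0\le T<2T_0$. There are $O(T_0^2)$ choices for $v$. Given $n$ and $v$, either of $u,u'$ determines at most two pairs. Also $u\le\eta/\psi(n)$, so $u,u'\ll T_0^2/\psi(n)$. With $P_0(k)=\prod_{p\mid k,\,p>T_0}(1+1/p)$, we have
\[
P\le3^{-T_0}\bigl(P_0(u)^{T_0+2}+P_0(u')^{T_0+2}\bigr)
\]
and
\[
\sum_{k\le U}P_0(k)^{T_0+2}\le U\prod_{p>T_0}\bigl(1+O(T_0p^{-2})\bigr)\ll U.
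\]
The partner of $n$ has weight at most $\psi(n)$. So these pairs contribute $O(\psi^*(n)T_0^43^{-T_0})$, and the sum over $n$ and dyadic $T_0$ is $O(1)$.

To sum \eqref{eq:extra} we use the randomness. For $V$ a power of two, let $Z_V(k)$ be the maximum, over $s$ modulo $k$, of the number of $v=(i,j)\in\Z^2$ with
\[
j>0,\quad V\le|v|<2V,\quad\|\Phi(v)\|<V^{-9/10},\quad\gcd(j,k)=1,\quad i\equiv sj\ (\mathrm{mod}\ k).
\]

\begin{lemma}\label{l:tangent}
Almost surely there is a number $C'$ such that, for all powers of two $U\ge V$,
\[
\sum_{k\le U}\frac k{\varphi(k)}Z_V(k)\le C'UV^{4/5}.
\]
\end{lemma}

\begin{proof}
The quantity $\Phi(v)-j\zeta+i\xi$ depends only on $\theta_0$ and $v$. So the events $\|\Phi(v)\|<V^{-9/10}$ have probability $O(V^{-9/10})$, and two of them are independent unless their vectors are proportional. There are $O(V^2\log2V)$ proportional pairs.

For fixed $k$, each $v$ with $\gcd(j,k)=1$ belongs to exactly one class $s$, and each class contains $O(V+V^2/k)$ vectors. The variances of the counts for the different $s$ therefore sum to $O(V^{11/10}\log2V)$. Thus
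\[
\EE Z_V(k)\ll V^{3/5}+V^{11/10}/k.
\]
If $k>8V^2$, then the vectors in one class are proportional. So all these $Z_V(k)$ are bounded by the largest count on a line through the origin, whose second moment is $O(V^{11/10}\log2V)$. Hence
\[
\EE\sup_{U\ge V}\frac1{UV^{4/5}}\sum_{k\le U}\frac k{\varphi(k)}Z_V(k)\ll V^{-1/5}\log2V,
\]
which is summable over $V$.
\end{proof}

In \eqref{eq:extra} choose $n$ with $\psi(n)\ge\psi(n')$, and suppose that $V\le|v|<2V$ and $u'\asymp U$. Since $u'=u+j$ and $u\psi(n)\le\eta<1$, we have $V\ll U\ll V/\psi(n)$. Also $u'\psi(n')\le\eta<V^{-9/10}$, so
\[
\psi(n')(|v|\eta)^{-1/2}\ll U^{-1}V^{-1/2}\min\bigl(U\psi(n),V^{-9/10}\bigr)^{1/2}.
\]
We have $i\equiv jn\pmod{u_n}$ and $\gcd(j,u_n)=1$, and $(n,v,u_n)$ determines at most two pairs. By Lemma~\ref{l:tangent}, the sum of \eqref{eq:extra} for fixed $n$ is
\[
\ll C'\psi^*(n)\sum_VV^{3/10}\sum_{U\ll V/\psi(n)}\min\bigl(U\psi(n),V^{-9/10}\bigr)^{1/2}
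\ll C'\psi^*(n)\sum_VV^{-3/20}\log2V.
\]
So the resonant pairs contribute $O(1+C')$ in total.

\subsection{Lattice points near the graph}

Let the pair be sparse or dense. In the sparse case $d>X^\kappa$. In the dense case, \eqref{eq:basic} and $\mu<X^\kappa$ give
\begin{equation}\label{eq:dense}
r\ge X^{1-2\kappa},\qquad\mu\gg X^{-\kappa},\qquad\psi(q),\psi(r)\le X^{-1+3\kappa}.
\end{equation}
The lines $y=qx-a$ and $y=rx-b$ meet at
\[
(x_0,y_0)=\Bigl(\frac{a-b}d,\frac{ra-qb}d\Bigr).
\]
Suppose that $x\in I$ satisfies $qx-\theta(x)=a+s$ and $rx-\theta(x)=b+s'$, with $|s|<\psi(q)$ and $|s'|<\psi(r)$. Then $x-x_0=(s-s')/d$ and $\theta(x)-y_0=(rs-qs')/d$. Hence
\begin{equation}\label{eq:near}
x_0\in\xi+2I_0,\qquad|y_0-\theta(x_0)|\ll1/J.
\end{equation}

Let $\omega\ge0$ be smooth, supported in $3I_0$ and equal to $1$ on $2I_0$. Fix an even function $K(y)\asymp(1+y^2)^{-1}$ such that $\widehat K$ is supported in $[-1,1]$ and smooth on $[0,\infty)$, with $\widehat K(0)=1$. One may take the convolution of the Poisson kernel with a suitable nonnegative band-limited Schwartz function. Put
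\[
\sigma(v)=\int\omega(x-\xi)e(ix-j\theta(x))\,dx=e(i\xi-j\zeta)\int\omega(x)e(ix-j\theta_0(x))\,dx.
\]
By van der Corput's lemma, $\sigma(v)\ll(1+|v|)^{-1/2}$. Outside $\mathcal C$, it decays faster than any power of $|v|$.

For a discrete subgroup $L$ of $\R^2$, the distribution $\nu_L=\sum_{v\in L}e(ix-jy)$ is a positive measure. Define
\begin{equation}\label{eq:rho}
\rho_R(L)=\int\omega(x-\xi)\,RK\bigl(R(y-\theta(x))\bigr)\,d\nu_L=\sum_{v\in L}\widehat K(j/R)\sigma(v).
\end{equation}

For $n<2X$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides weights $|w_n(h)|\le1$, supported on divisors $h\le X^\varepsilon$ of $n$, with
\[
\mathbf 1_{a\text{ admissible for }n}\le\sum_{h\mid a}w_n(h),\qquad\sum_h\frac{w_n(h)}h\ll f(n).
\]
When $f=1$ we use only $h=1$. For such divisors $h\mid q$ and $h'\mid r$, put $E=hh'$ and
\[
\Lambda'=\{(kq-k'r,\,k-k'):k\in h^{-1}\Z,\ k'\in h'^{-1}\Z\}.
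\]
Then $\Lambda\subset\Lambda'\subset\Z\times E^{-1}\Z$ and $E\Lambda'\subset\Lambda$. The measure $\nu_{\Lambda'}$ gives mass $E/d$ to each point $(x_0,y_0)$ with $h\mid a$ and $h'\mid b$. Put $\Delta=\rho_J(\Lambda')-\sigma(0)$. By \eqref{eq:basic} and \eqref{eq:near}, there are constants $C_1,C_2$ such that
\begin{equation}\label{eq:sieved}
\int_IF_qF_r\le C_1\psi^*(q)\psi^*(r)+C_2\,\psi(q)\psi(r)\sum_{h,h'}\frac{w_q(h)w_r(h')}{hh'}\,\Delta.
\end{equation}

For each $X$, the number of triples $(N,h,h')$ is $\lesssim1$. Fix $X,N,h,h'$. We shall bound the sum over pairs of $\psi(q)\psi(r)w_q(h)w_r(h')\Delta$ by a random variable which \emph{does not depend on $S$ or $\psi$}, and whose expectation is $\lesssim X^{-\kappa_4/2}$. The sum of these variables over $X,N,h,h'$ is then almost surely finite, and Proposition~\ref{p:second} follows.

Once $N$ is fixed, $\mu$, $J$ and $\Delta$ depend on the pair but not on $\psi$. So we may speak of sparse and dense pairs among all integer pairs with $X\le q<2X$, $q^{1/4}<r<q$, $N\le r^{2+\kappa}$, $h\mid q$ and $h'\mid r$.

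\subsection{Sparse pairs}

We use the refined decoupling theorem. It is due to Guth, Iosevich, Ou and Wang \cite{GIOW} for the paraboloid, building on \cite{BD}. For the cone, see Harris \cite{Har} and \cite[Theorem 9]{GGG}.

Let $R$ be large, and let $A$ run over boundedly overlapping intervals of length $R^{-1/2}$ in $[-1,1]$. Put $p_c(x)=c_0+c_1x+c_2x^2$ and
\[
\Gamma_A=\{s(1,x,x^2):R/4\le|s|\le R,\ x\in A\}.
\]
We treat the two signs of $s$ separately. The unit neighbourhood of $\Gamma_A$ then lies in a box of dimensions about $R\times R^{1/2}\times1$, whose dual box is comparable to $\{c:R\max_A|p_c|\le1\}$. Tile $\R^3$ by translates $\tau$ of the dual box. A \emph{wave packet} $G_\tau$ has Fourier support in a slight enlargement of the first box, and decays rapidly outside $R^{\varepsilon'}\tau$.

The theorem states the following, for $\varepsilon'$ small in terms of $\varepsilon$. Take any collection of such tiles, with one wave packet for each. If each point of a subset $\Omega$ of the unit ball lies in at most $n$ of the boxes $2R^{\varepsilon'}\tau$, then
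\begin{equation}\label{eq:refined}
\int_\Omega\Bigl|\sum_\tau G_\tau\Bigr|^6\ll R^{\varepsilon/2}\,n^2\sum_\tau\|G_\tau\|_6^6.
\end{equation}

\begin{lemma}\label{l:dec}
Let $G_A:\R^3\to\mathbb C$ be bounded by $R^{10}$ and have Fourier support in $\Gamma_A$. Suppose that functions $H_A\ge0$ satisfy
\begin{equation}\label{eq:local}
|G_A(c')|\ll\bigl(1+R\max_A|p_{c-c'}|\bigr)^2H_A(c)\qquad(c,c'\in\R^3).
\end{equation}
Let $H_0\ge1$ and $\Omega=\{|c|\le1:\sum_AH_A(c)\le H_0\}$. Then
\[
\int_\Omega\Bigl|\sum_AG_A\Bigr|^6\ll R^\varepsilon H_0^2\sum_A\int_{|c|\le R^\varepsilon}|G_A|^4+R^{-100}.
\]
\end{lemma}

\begin{proof}
Take a Schwartz function $\phi$ with $|\phi|\ge1$ on the unit ball and Fourier support in the unit ball. Using a band-limited Schwartz partition of unity adapted to the tiles, write $\phi G_A=\sum_\tau G_\tau$. Then $\sum_\tau\|G_\tau\|_4^4\ll\|\phi G_A\|_4^4$.

We may discard packets with $\|G_\tau\|_\infty<R^{-200}$, and those for which $R^{\varepsilon'}\tau$ misses the unit ball. The others fall into $O(\log R)$ classes with $\|G_\tau\|_\infty\asymp\alpha$. By \eqref{eq:local}, if $c\in2R^{\varepsilon'}\tau$ then $\alpha\ll R^{2\varepsilon'}H_A(c)$. So \eqref{eq:refined} applies to each class with $n\ll R^{O(\varepsilon')}H_0/\alpha$. Since $\|G_\tau\|_6^6\ll\alpha^2\|G_\tau\|_4^4$, the lemma follows.
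\end{proof}

Fix a sparse pair and put $V_0=J^{1/2}X^{\kappa_3}$. Since $2V_0^2<d$, all vectors of $\Lambda$ with $|v|\le V_0$ are proportional. If there is a nonzero one, let $v_0$ be a primitive one and put $\Lambda_0=\Lambda'\cap\R v_0$. Then $|v_0|>X^{\kappa_2}$, the second coordinate of $v_0$ is nonzero, and $\Lambda_0=\Z v_0/E'$ for some $E'\mid E$. If there is no such vector, put $\Lambda_0=\{0\}$. In either case every $v\in\Lambda'\setminus\Lambda_0$ has $|v|>V_0/E$.

\smallskip
\emph{The line $\Lambda_0$.} For $v\in\Z^2$ with $j\ne0$, let
\[
M(v)=\max_{1\le E'\le X^{2\varepsilon}}\ \max_{n\le X^2}\Bigl|\sum_{k=1}^n\sigma(kv/E')\Bigr|.
\]
The terms of the sum are orthogonal as functions of $\zeta$ on an interval of length $E'$. The Rademacher--Menshov inequality therefore gives $\EE M(v)\lesssim|v|^{-1/2}$. Write $M=M(v_0)$, or $M=0$ if $\Lambda_0=\{0\}$. By partial summation,
\begin{equation}\label{eq:line}
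\rho_R(\Lambda_0)=\sigma(0)+O(M)\qquad(1\le R\le J).
\end{equation}
For a pair in $S$ we have $\psi(r)\le r/N\le1/J\le X^{2\kappa_3}|v_0|^{-2}$. So $(*)$, with $n=q$, gives
\begin{equation}\label{eq:linesum}
\sum_{q,r\in S}\psi(q)\psi(r)M\lesssim X^{2\kappa_3}\sum_{X^{\kappa_2}<|v|\le X,\ j\ne0}\frac{M(v)}{|v|^2}.
\end{equation}
The right side has expectation $\lesssim X^{2\kappa_3-\kappa_2/2}$.

\smallskip
\emph{The other frequencies.} Let $\mathcal R=\{2^kJ:k\in\Z\}$ and $R_0=d^{2/3}X^{-\kappa_4}$. Note that $R_0\ge d^{1/2}\ge X^{\kappa/2}$. Take a smooth $\chi$ supported on $\frac14\le|s|\le1$, with $\sum_k\chi(2^ks)=1$ for $s\ne0$. For $R'\in\mathcal R\cap[1,J]$ and $R\in\mathcal R\cap[R_0,2R']$, put
\[
G_{R,R'}=\sum_{v\in\Lambda'\setminus\Lambda_0}\chi(j/R)\widehat K(j/R')\sigma(v).
\]
Let $G^*$ be the largest of the numbers $|G_{R,R'}|$, or $0$ if there are none.

Recall that the points of a planar lattice in a symmetric convex set are either collinear or $O(\text{area}/\text{covolume})$ in number. So $\Lambda'\setminus\Lambda_0$ has $\lesssim Z^2/d+Z/V_0$ vectors with $|v|\le Z$. The nonzero vectors outside $\mathcal C$ contribute negligibly, because they have $|v|>X^{\kappa_2}/E$. Therefore
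\[
\sum_{\substack{v\in\Lambda'\setminus\Lambda_0\\|j|\le\min(R_0,J)}}|\sigma(v)|\lesssim\frac{R_0^{3/2}}d+\frac{J^{1/2}}{V_0}\ll X^{-\kappa_4},
\]
and so
\begin{equation}\label{eq:split}
|\rho_{R'}(\Lambda')-\rho_{R'}(\Lambda_0)|\lesssim X^{-\kappa_4}+G^*.
\end{equation}

Put
\[
H=1+\max_{R'\in\mathcal R\cap[1,J]}\bigl(\rho_{R'}(\Lambda')+\rho_{R'}(\Lambda_0)\bigr),
\]
and call the pair \emph{bad} if $G^*>X^{-\kappa_4}H$. If it is not bad, then \eqref{eq:line} and \eqref{eq:split} give $H\ll1+M$. Using them once more, we find that in all cases
\begin{equation}\label{eq:Delta}
|\Delta|\ll M+X^{-\kappa_4/2}+H\mathbf 1_{\rm bad}.
\end{equation}
The first two terms are acceptable, by \eqref{eq:linesum}. It remains to treat the third.

\smallskip
\emph{Bad pairs.} Let $c\in\R^3$ consist of the three lowest coefficients of $\theta_0-\theta_*$. Fix $\xi$, $\zeta$ and the other coefficients, and let $c$ vary in $\R^3$. Write $\omega=\sum_A\omega_A$, with $\omega_A\ge0$ supported in $A$ and smooth at scale $R^{-1/2}$. Replacing $\omega$ by $\omega_A$ gives decompositions
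\[
G_{R,R'}=\sum_AG_A,\qquad\rho_R(\Lambda')+\rho_R(\Lambda_0)=\sum_AH_A.
\]
Since $\rho_{2J}\ll\rho_J$, we have $\sum_AH_A\ll H$.

As a function of $c$, $G_A$ has Fourier support in $\Gamma_A$. The multiplier $\chi(s)\widehat K(sR/R')$ is uniformly smooth, so its inverse Fourier transform is $O(K)$. Writing $G_A$ as an integral against $\nu_{\Lambda'}-\nu_{\Lambda_0}$, as in \eqref{eq:rho}, we get $|G_A|\ll H_A\ll ER$. Since $K(y+s)\ll(1+|s|)^2K(y)$, condition \eqref{eq:local} holds.

We now bound the fourth moments in Lemma~\ref{l:dec}. Let $|c|\le R^\varepsilon$, and let $s$ be the value of $\theta_0'$ at the centre of $A$, so that $|s|\lesssim1$. Each term of $G_A$ is $O(R^{-1/2})$. By integration by parts, we need only keep the $v\in\Lambda'\setminus\Lambda_0$ with
\[
R/4\le|j|\le R,\qquad|i-sj|\le R^{1/2}X^{3\varepsilon}.
\]
Let $n(s)$ be their number. Their second coordinates are distinct, because two vectors of $\Lambda'$ with the same $j$ differ by at least $d/E$. These coordinates lie in $E^{-1}\Z$ and form at most $n(s)^3$ additive quadruples. We integrate first in $c_0$ and then in $c_1$, which translates $s$. This gives, up to a negligible error,
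\[
\sum_A\int_{|c|\le R^\varepsilon}|G_A|^4\lesssim R^{-3/2}\int_{|s|\lesssim1}n(s)^3\,ds.
\]

For each $s$ there are two possibilities. Either $n(s)\lesssim R^{3/2}/d$, or the vectors counted are multiples of one primitive $(i_1,j_1)\in\Lambda'\setminus\Lambda_0$. In the second case $n(s)\ll R/|j_1|$ and $|s-i_1/j_1|\lesssim R^{-1/2}$. We multiply $(i_1,j_1)$ by $E$ and use $R\le2J$. Then
\[
\sum_A\int_{|c|\le R^\varepsilon}|G_A|^4\lesssim Q:=\mu^{-3}+J\sideset{}{'}\sum_v|v|^{-3},
\]
where the sum is over $v\in\Lambda$ with $V_0<|v|\le X^2$ and $|i|<X^{1/4}|j|$. Also $R^{-100}\le\mu^{-3}$.

By Lemma~\ref{l:dec} and Markov's inequality, the probability that the pair is bad and $H_0\le H<2H_0$ is $\lesssim X^{6\kappa_4}H_0^{-4}Q$. Summing over dyadic $H_0$ gives
\[
\EE(H\mathbf 1_{\rm bad})\lesssim X^{6\kappa_4}Q.
\]

We use $\psi(q)\psi(r)\le\mu/N$ and sum over all sparse pairs. The first term of $Q$ gives
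\[
\sum\frac1{N\mu^2}\le N\sum_{\substack{q,r<2X\\qr\ge NX^\kappa}}\frac1{(qr)^2}\lesssim X^{-\kappa}.
\]
A pair can be bad only if $2J\ge R_0$, and then $\mu\ll V_0X^{2\kappa_4-\kappa_3}$. Moreover $\mu J/N=d/N\le\mu/r$. By $(*)$ with $n=r$, the second term of $Q$ gives
\[
\lesssim X^{2\kappa_4-\kappa_3}\sum_{r<2X}\frac1r\sum_{0<|v|\le X^2}\frac1{|v|^2}\lesssim X^{2\kappa_4-\kappa_3}.
\]
Hence $\EE\sum(\mu/N)H\mathbf 1_{\rm bad}\lesssim X^{8\kappa_4-\kappa_3}$. This completes the treatment of the sparse pairs.

\subsection{Dense pairs}

In this subsection only, $\lesssim$ also absorbs factors $X^{O(\kappa)}$. Let $\mathsf M$ be the matrix with entry $\Delta$ at each dense pair $(q,r)$ and $0$ elsewhere. The condition that a pair in $S$ has the given value of $N$ is a union of two disjoint product conditions. By \eqref{eq:dense}, the relevant vectors $(\psi(q)w_q(h))_q$ and $(\psi(r)w_r(h'))_r$ have $\ell^2$ norm $\lesssim X^{-1/2}$. It therefore suffices to prove that
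\begin{equation}\label{eq:op}
\EE\|\mathsf M\|_{\rm op}\lesssim X^{99/100}.
\end{equation}

We have $\Delta=\sum_{0\ne v\in\Lambda'}\widehat K(j/J)\sigma(v)$. Write $\mathsf M=\mathsf M_0+\mathsf M_1$, where $\mathsf M_1$ contains the terms with $v\in\mathcal C$ and $|j|>X^{49/50}$. At the cost of a factor $E$, we may let $\zeta$ range over an interval of length $E$. Then the characters $e(i\xi-j\zeta)$ that occur are orthonormal.

By $(*)$, each nonzero $v\in\Z\times E^{-1}\Z$ with $|v|\le X^{99/100}$ lies in $\Lambda'$ for $\lesssim X$ pairs. Larger $v$ contribute negligibly to $\mathsf M_0$. So the Hilbert--Schmidt norm satisfies
\[
\EE\|\mathsf M_0\|_{\rm HS}^2\lesssim X\cdot X^{49/50},
\]
which is acceptable.

For $\mathsf M_1$ we estimate $\EE\operatorname{tr}(\mathsf M_1\mathsf M_1^*)^2$. This is a sum over closed walks of four edges, with lattices $\Lambda_1',\dots,\Lambda_4'$, and over vectors $v_t=(i_t,j_t)\in\Lambda'_t$.

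Put $L=X^{1/5}$. Split $\omega=\sum\omega_A$ smoothly along equally spaced intervals $A$ of length $\asymp1/L$, and let $\sigma_A$ be the corresponding part of $\sigma$. Split the range $|j|\lesssim X$ into intervals $B$ of length $X^{4/5}$. We call $(A,B)$ a \emph{cell}, and we expand each of the four factors over cells.

The density of $\theta_0$ is smooth. So a quadruple of cells contributes negligibly to the expectation unless
\[
\Bigl|\sum_{t=1}^4(-1)^tj_tx_t^k\Bigr|\le X^\varepsilon\qquad(k=0,1,2)
\]
for some $x_t\in A_t$ and $j_t\in B_t$. We claim that, given the first cell, the number of such quadruples is $\lesssim L^{7/2}$.

To see this, pass to the centres of the cells and put $z_t=(-1)^tj_t/X^{4/5}$. Each $z_t$ runs over a $1$-separated set with $|z_t|\lesssim L$. Also $|\sum z_tp(x_t)|\lesssim1$ for every quadratic $p$ with bounded coefficients. Suppose, say, that $x_2\le x_3\le x_4$, with gaps about $k/L$ and $k'/L$. We count a zero gap as $1/L$.

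The polynomial $(x-x_2)(x-x_4)$ leaves
\[
\lesssim\min\bigl(L,L^2/(kk')\bigr)\le L^{3/2}(kk')^{-1/2}
\]
choices for $z_3$. Then $x-x_4$ leaves $\lesssim L/(k+k')$ choices for $z_2$, and the constant polynomial leaves $\lesssim1$ choices for $z_4$. Summing over the $O(L)$ values of $x_2$ and over $k,k'\ll L$ proves the claim.

For these quadruples of cells, fix $\theta_0$ and average over $(\xi,\zeta)$. Only the terms with $v_1-v_2+v_3-v_4=0$ survive. We have $\sigma_A(v)\ll X^{-49/100}$ by van der Corput's lemma. By integration by parts, $\sigma_A(v)$ is negligible unless $|i-j\theta_0'(x_A)|\lesssim X^{4/5}$, where $x_A$ is the centre of $A$. Thus each cell confines its vector to a square of side $\lesssim X^{4/5}$. Since $|\theta_0''|\asymp1$, each vector is compatible with $\lesssim X^{1/50}$ cells.

Fix the walk. Since $|v_1|\ll J\lesssim d$, there are $\lesssim X$ choices for $v_1$. Given $v_1$ and the cells, we subtract one solution $(v_2,v_3,v_4)$ from all the others. So the number of solutions is at most the number of triples
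\[
u_t\in\Lambda_t',\qquad|u_t|\lesssim X^{4/5},\qquad u_2-u_3+u_4=0.
\]

We sum this number over all walks by choosing the triple first, and then the vertices along the edges $2,3,4$. The first vertex has $O(X)$ choices. By $(*)$ and \eqref{eq:dense}, an edge with $u_t\ne0$ leaves $\lesssim1$ choices for the next vertex. An edge with $u_t=0$ leaves $O(X)$ choices. Either none, one or all of the $u_t$ vanish, so the sum is
\[
\lesssim X\cdot X^{16/5}+X^2\cdot X^{8/5}+X^4\ll X^{21/5}.
\]
Altogether,
\[
\EE\operatorname{tr}(\mathsf M_1\mathsf M_1^*)^2\lesssim X^{-49/25}\cdot X\cdot X^{1/50}\cdot X^{7/10}\cdot X^{21/5}=X^{99/25}.
\]
Taking fourth roots gives \eqref{eq:op}. This proves Proposition~\ref{p:second}, and with it Theorem~\ref{t:main}.

\section{Proof of Theorem \ref{t:linear}}

The construction is a variant of those in \cite{DS,Ram}. Fix $0<\eta<1/10$, and divide $(\R/\Z)^2$ into $O(\eta^{-2})$ squares of side at most $\eta$. By Mertens' theorem and the pigeonhole principle, there is a number $A=A(\eta)$ with the following property. For every large $z$, there are a set $\mathcal P$ of primes in $[z,z^A]$, numbers $\beta_0,\gamma_0\in[0,1)$ and integers $b_p,c_p$ such that
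\[
\sum_{p\in\mathcal P}\frac1p\ge\frac3\eta,\qquad|p\beta-b_p-\beta_0|\le\eta,\qquad|p\gamma-c_p-\gamma_0|\le\eta\qquad(p\in\mathcal P).
\]
Let $Q$ be a large integer with $Q\equiv-b_p\pmod p$ for all $p\in\mathcal P$, and put
\[
q_p=\frac{Q+b_p}p,\qquad\psi(q_p)=\frac\eta p.
\]
For large $Q$ the $q_p$ are distinct.

Suppose that $x\in[0,1]$ and $|q_px-a-\beta x-\gamma|<\psi(q_p)$. Multiplying by $p$ gives
\[
\|(Q-\beta_0)x-\gamma_0\|<3\eta.
\]
So all the approximation intervals of the block $\{q_p\}$ lie in one set of measure $O(\eta)$.

It remains to choose $Q$ so that the block contributes enough to \eqref{eq:DS}. A prime $p'\in\mathcal P\setminus\{p\}$ divides $q_p$ only if $b_p-b_{p'}=kp'$ for some integer $k$. In that case
\[
|\beta p-(\beta+k)p'|\le2\eta.
\]
Since $\beta\ne0$, each pair $(p',k)$ allows $O_\beta(1)$ values of $p$, and they satisfy $p\gg_\beta(1+|k|)z$. Hence
\[
\sum_{p\in\mathcal P}\frac1p\sum_{\substack{p'\in\mathcal P\setminus\{p\}\\p'\mid q_p}}\frac1{p'}\ll_{\beta,\eta}\frac{\log z}z.
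\]
We fix $z$ so large that the left side is less than $1$.

As $Q$ runs through its residue class, $q_p$ is equidistributed modulo every prime $\ell\notin\mathcal P\setminus\{p\}$. We have $\varphi(n)/n\ge1-\sum_{\ell\mid n}1/\ell$ and $\sum_\ell\ell^{-2}<1/2$. Averaging over $Q$, we find arbitrarily large $Q$ with
\[
\sum_{p\in\mathcal P}\frac{\varphi(q_p)}{q_p}\psi(q_p)\ge\eta\Bigl(\frac12\sum_{p\in\mathcal P}\frac1p-1\Bigr)\ge1.
\]

Carry out this construction for $\eta=2^{-n}$ with $n\ge4$, choosing each block beyond the previous ones, and put $\psi=0$ elsewhere. Then \eqref{eq:DS} diverges, while $\lambda(W_\theta(\psi))=0$ by the Borel--Cantelli lemma. This proves Theorem~\ref{t:linear}.

\end{document}
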